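\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\osc}{osc}

\title[Second order regularity for complex Hessian equations]{Sharp second order regularity of bounded solutions to complex Hessian equations on compact Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that bounded solutions of the complex Hessian equation on a compact Hermitian manifold belong to $W^{2,p}$ for all $p<\infty$ when the density is positive and continuous, and to $C^2$ when it is Dini continuous. The density may depend on the solution. For a given $p$, it suffices that the logarithm of the density lie within $c_n/p$ of a continuous function. The order $1/p$ and the Dini condition are both optimal. For the Monge--Amp\`ere equation on a compact K\"ahler manifold, we obtain $W^{2,1+\delta}$ regularity for every density bounded between positive constants. These results extend Fang's smoothness theorem and the Schauder estimates of Li--Wang--Zheng and Jin--Liu--Zhang.
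\end{abstract}

\maketitle

\section{Introduction}

The complex Hessian equations interpolate between the Poisson equation and the complex Monge--Amp\`ere equation. Let $(X,\omega)$ be a connected compact Hermitian manifold of dimension $n$, and let $2\le m\le n$. We are concerned with bounded $(\omega,m)$-subharmonic solutions of
\begin{equation}\label{eq:f}
(\omega+dd^c\varphi)^m\wedge\omega^{n-m}=e^{f(\cdot,\varphi)}\omega^n .
\end{equation}
When $f$ is smooth and does not involve the unknown, the equation is solvable after adding a constant to $f$. This is due to Yau \cite{Yau} and Tosatti--Weinkove \cite{TW} for $m=n$, to Hou--Ma--Wu \cite{HMW} and Dinew--Ko{\l}odziej \cite{DK} on K\"ahler manifolds, and to Sz\'ekelyhidi \cite{Sze} and Zhang \cite{Zha} in general.

For smooth $f$ depending on the unknown, Sz\'ekelyhidi--Tosatti \cite{ST} proved that bounded solutions are smooth when $m=n$ and $\omega$ is K\"ahler. Badiane--Lu--Zeriahi \cite{BLZ} gave an elliptic proof, valid on Hermitian manifolds, and Fang \cite{Fa26} proved smoothness for all $m$.

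A second line of work lowers the regularity of the data. Chen--He \cite{CH} treated the Monge--Amp\`ere equation with densities in $W^{1,p}$, $p>2n$. Answering a question of Chen and Cheng, Li--Wang--Zheng \cite{LWZ} showed that a positive $C^\alpha$ density gives a $C^{2,\alpha}$ solution on a compact K\"ahler manifold. Xu extended this to all $m$ (see \cite[\S1]{JLZ}), and Jin--Liu--Zhang \cite{JLZ} removed the K\"ahler hypothesis. All these results require a H\"older modulus of continuity.

For the real Monge--Amp\`ere equation more is known. Strictly convex solutions lie in every $W^{2,p}_{\rm loc}$ if the density is positive and continuous \cite{Caf}, and in $W^{2,1+\delta}_{\rm loc}$ if it is bounded between positive constants \cite{DFS,Sch}. In the complex case, Cheng--Xu \cite{CX} obtained $W^{2,p}$ estimates for small perturbations of a smooth solution. Because of Pogorelov type examples, purely local results need an a priori assumption on the solution; see \cite{Lyu,JLZ2} for recent local work on Hessian equations.

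We show that on a compact manifold no such assumption is needed. By a \emph{modulus} we mean a continuous, concave, nondecreasing function $\mu$ on $[0,\infty)$ with $\mu(0)=0$. It is \emph{Dini} if $\int_0^1\mu(r)\,dr/r<\infty$.

\begin{MainTheorem}
Let $(X,\omega)$ be a compact Hermitian manifold, $2\le m\le n$, and let $\varphi$ be a bounded $(\omega,m)$-subharmonic solution of \eqref{eq:f}.
\begin{enumerate}
\item If $f$ is continuous, then $\varphi\in W^{2,p}(X)$ for all $p<\infty$. In particular $\varphi\in C^{1,\beta}(X)$ for all $\beta<1$.
\item If $f$ is locally Dini continuous, then $\varphi\in C^2(X)$.
\item If $f$ is locally $C^\alpha$, $0<\alpha<1$, then $\varphi\in C^{2,\alpha}(X)$. If $f$ is smooth, so is $\varphi$.
\end{enumerate}
The same conclusions hold for right-hand sides $e^{f(\cdot,\varphi,d\varphi)}$, provided that $\varphi\in C^1(X)$.
\end{MainTheorem}

Part (3) recovers the regularity statements of \cite{Fa26} and \cite{JLZ}. To our knowledge, (1) and (2) are new even for $m=n$ on K\"ahler manifolds. In the gradient dependent case we impose no additional positivity on $\omega+dd^c\varphi$, in contrast with the second order estimates of \cite{PPZ,DZ}.

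Part (1) comes from a result on discontinuous densities, that is, on the equation
\begin{equation}\label{eq:h}
(\omega+dd^c\varphi)^m\wedge\omega^{n-m}=e^{h}\omega^n,\qquad h\in L^\infty(X).
\end{equation}

\begin{theorem}\label{thm:bounded}
Let $\varphi$ be a bounded $(\omega,m)$-subharmonic solution of \eqref{eq:h}.
\begin{enumerate}
\item[(a)] There is $c_n>0$, depending only on $n$, such that $\varphi\in W^{2,p}(X)$ whenever $1<p<\infty$ and $\operatorname{dist}_{L^\infty}(h,C^0(X))<c_n/p$.
\item[(b)] If $m=n$ and $\omega$ is K\"ahler, then $\varphi\in W^{2,1+\delta}(X)$ for some $\delta>0$ depending only on $(X,\omega)$ and $\|h\|_\infty$.
\end{enumerate}
\end{theorem}

Neither the order $1/p$ nor the Dini condition can be improved.

\begin{theorem}\label{thm:sharp}
For each $2\le m\le n$ there is a flat torus on which the following hold.
\begin{enumerate}
\item[(a)] For every large $p$, equation \eqref{eq:h} has a continuous solution $\varphi\notin W^{2,p}$ with $\|h\|_\infty\le C_n/p$.
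\item[(b)] For every modulus $\mu$ which is not Dini, \eqref{eq:h} has a continuous solution with $\Delta\varphi\notin L^\infty$, where $h$ has modulus of continuity $\mu$.
\end{enumerate}
\end{theorem}

Two questions remain open. We do not know whether Theorem~\ref{thm:bounded}(b) holds for $m<n$ or for non-K\"ahler metrics. Nor do we know whether, for smooth $f$ depending on the gradient, the hypothesis $\varphi\in C^1$ can be weakened to Lipschitz continuity.

Let us describe the proof. As in \cite{BLZ,Fa26}, the domination principle reduces the problem to a priori estimates for smooth solutions $u$. As in \cite{ST,LWZ,JLZ}, we deform $u$ by a parabolic flow $\psi$. Our flow is driven by a fixed smooth approximation of $h$, so that its speed $v=\p_t\psi$ is uniformly small. Write $S=n+\Delta\psi$.

The first step is the bound $S\le Ct^{-\gamma}$, with $\gamma$ as small as we wish. It combines the computation of \cite{HMW,Sze} with a comparison of the times $t$ and $2t$. Such a comparison is the key to \cite{JLZ}, where H\"older continuity makes the errors summable over dyadic times. Here they are not summable, and we absorb them in the factor $t^{-\gamma}$.

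The second step is the main new point: $\int S^p$ can be controlled \emph{backward} in time. If $|v|\le 1/(60p)$, then $\int S^p(1-60p^2v^2)$, taken against a fixed volume form, increases along the flow up to lower order terms. Forward integral estimates for the trace appear in \cite{CH,LWZ}. The weight in $v$ is in the spirit of the Bellman function proof of Calder\'on--Zygmund estimates in \cite{NV}. The two steps together bound $\Delta u$ in $L^p$.

Finally, running the flow forward with exponent $p$ and backward with a larger exponent gives a reverse H\"older inequality for $\Delta u$. Because the admissible speed has order $1/p$, the resulting Moser iteration converges exactly under the Dini condition.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects algebraic facts and results on weak solutions. The a priori estimates are proved in Section~\ref{sec:est}. Section~\ref{sec:reg} contains the proofs of the theorems above.

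\section{Preliminaries}\label{sec:prelim}

\subsection{Symmetric functions and G{\aa}rding cones}
Let $\sigma_k(A)$ be the $k$-th elementary symmetric function of the eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ of a Hermitian matrix $A$. The cone $\Gamma_m=\{\sigma_1>0,\dots,\sigma_m>0\}$ is convex and is a component of $\{\sigma_m>0\}$. On it the function
\[
F(A)=\log\Big(\sigma_m(A)\big/\tbinom nm\Big)
\]
is elliptic and concave \cite{Gar}. For diagonal $A\in\Gamma_m$ put
\[
S=\operatorname{tr}A,\qquad F^{ii}=\frac{\sigma_{m-1}(\lambda|i)}{\sigma_m(\lambda)},\qquad \F=\sum_iF^{ii},\qquad b_i=\frac{\sigma_{m-2}(\lambda|1i)}{\sigma_m(\lambda)}\quad(i>1),
\]
where $\lambda|i$ and $\lambda|1i$ denote $\lambda$ with the indicated entries omitted. Then $b_i>0$ and $(\lambda_1-\lambda_i)b_i=F^{ii}-F^{11}$. For a complex matrix $H$, and for $A'\in\Gamma_m$, set
\[
\mathcal C(H)=-D^2F(A)[H,H^*],\qquad \mathcal D(A,A')=F(A)+DF(A)[A'-A]-F(A')\ge0 .
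\]

\begin{lemma}\label{lem:alg}
Let $A\in\Gamma_m$ be diagonal.
\begin{enumerate}
\item $|A|\le S\le n\lambda_1$, $\sum_i F^{ii}\lambda_i=m$ and $F^{ii}\ge1/S$. Moreover, with dimensional constants, $c(S/\sigma_m)^{1/(m-1)}\le\F\le CS^{m-1}/\sigma_m$.
\item $\mathcal C(H)\ge|H|^2/S^2$ and $\mathcal C(H)\ge\sum_{i>1}b_i|H_{i\bar1}|^2$.
\item If $\mathcal D=\mathcal D(A,A')\le1/(8n)$, then $\lambda_1(A')\ge(1-3n\sqrt{\mathcal D})\lambda_1(A)$.
\end{enumerate}
\end{lemma}

The first inequality in (2) is due to Xu. We recall its proof, and that of $F^{ii}\ge1/S$, from \cite[\S2.1]{JLZ}.

\begin{proof}
(1) We have $|A|^2=S^2-2\sigma_2<S^2$, and $\sum F^{ii}\lambda_i=m$ by homogeneity. Subtracting $s<1/F^{ii}$ from $\lambda_i$ multiplies $\sigma_m$ by $1-sF^{ii}>0$. So the matrix stays in $\Gamma_m$, and $s<S$. The bounds for $\F=(n-m+1)\sigma_{m-1}/\sigma_m$ follow from the Newton--Maclaurin inequalities.

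(2) Splitting $H$ into its Hermitian and skew-Hermitian parts, we may assume in the first inequality that $H=H^*$. By hyperbolicity, $\sigma_m(A+sH)=\sigma_m(A)\prod_j(1+s\rho_j)$ with real $\rho_j$, and $\mathcal C(H)=\sum\rho_j^2$. If $s^2\mathcal C(H)<1$, then $A\pm sH\in\Gamma_m$, so $2|s||H|\le|A+sH|+|A-sH|\le2S$. The second inequality follows from concavity and the formula
\[
\mathcal C(H)=-\sum_{i,j}F_{\lambda_i\lambda_j}H_{i\bar i}\overline{H_{j\bar j}}+\sum_{i\ne j}\frac{\sigma_{m-2}(\lambda|ij)}{\sigma_m(\lambda)}|H_{i\bar j}|^2 .
\]

(3) Let $H=A'-A$. Taylor's formula and (2) give $2\mathcal D\ge|H|^2/(S+\sqrt n|H|)^2$. Hence $|H|\le2\sqrt{2\mathcal D}\,S\le3n\sqrt{\mathcal D}\,\lambda_1(A)$.
\end{proof}

\subsection{Complex Hessian equations}
We write $dd^c=\sqrt{-1}\p\bar\p$, $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, $\omega_u=\omega+dd^cu$ and $\Delta u=g^{i\bar j}u_{i\bar j}$. Let $A_u$ be the matrix of $\omega_u$ in a unitary frame, and $S_u=n+\Delta u$ its trace. A smooth function $u$ is \emph{admissible} if $A_u\in\Gamma_m$; then $\omega_u^m\wedge\omega^{n-m}=e^{F(A_u)}\omega^n$. Integral norms refer to the probability measure $dV$ proportional to $\omega^n$. For $M\ge1$ let
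\[
\U_M=\{u\text{ smooth and admissible}:\ |u|\le M,\ |F(A_u)|\le M\}.
\]

\subsubsection{Weak solutions}
We use the following known results.
\begin{enumerate}
\item[(W1)] For $H\in C^\infty(X)$ there is an admissible $u$ with $F(A_u)=u+H$ \cite[Theorem 3.17]{KN16}. The maximum principle gives $\|u\|_\infty\le\|H\|_\infty$.
\item[(W2)] If $u,u'\in\U_M$ have supremum $0$, then $\|u-u'\|_\infty\le C_M\|u-u'\|_1^a$ for some $a=a(n,m)>0$ \cite[Theorem 3.11]{KN16}. Each $\U_M$ is relatively compact in $L^1$, since $\Delta u\ge-n$. It is therefore relatively compact in $C^0(X)$, and so equicontinuous.
\item[(W3)] The measure $\omega_u^m\wedge\omega^{n-m}$ is defined for bounded $(\omega,m)$-subharmonic $u$ and is weakly continuous under uniform convergence \cite{KN23}. Two such functions with $e^{-u}\omega_u^m\wedge\omega^{n-m}=e^{-u'}\omega_{u'}^m\wedge\omega^{n-m}$ coincide, by the domination principle \cite{Fa25}, \cite[\S2.2.2]{Fa26}.
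\end{enumerate}

Convolution in charts and a partition of unity give smoothing operators $\Pi_r$, $0<r\le r_0\le1$, which average over balls of radius $r$. For bounded $k$ we have $\|\Pi_rk\|_{C^2}\le Cr^{-2}\|k\|_\infty$, and $\Pi_rk\to k$ almost everywhere as $r\to0$. If $k$ has modulus $\mu$, then $|\Pi_rk-k|\le\mu(r)$, and $\Pi_rk$ has modulus $C(\mu(s)+\|k\|_\infty s)$.

\begin{lemma}\label{lem:approx}
A bounded solution $\varphi$ of \eqref{eq:h} is continuous. With $M=1+2\|h-\varphi\|_\infty$, there are $u_j\in\U_M$ and $s_j\to0$ such that $u_j\to\varphi$ uniformly and
\begin{equation}\label{eq:approx}
F(A_{u_j})=\Pi_{s_j}h+(u_j-\Pi_{s_j}\varphi).
\end{equation}
The last bracket tends to $0$ uniformly.
\end{lemma}

\begin{proof}
Take any $s_j\to0$ and solve \eqref{eq:approx} by (W1). By (W2), a subsequence converges uniformly to a continuous $(\omega,m)$-subharmonic function $u$. By (W3), $\omega_u^m\wedge\omega^{n-m}=e^{u-\varphi+h}\omega^n$, and hence $u=\varphi$.
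\end{proof}

\subsubsection{The Hessian flow}
Let $u$ be admissible and $h_0\in C^\infty(X)$. By Phong--T\^o \cite[Theorem 1]{PT}, the problem
\begin{equation}\label{eq:flow}
\p_t\psi=F(A_\psi)-h_0,\qquad\psi(0)=u
\end{equation}
has a smooth admissible solution on $X\times[0,\infty)$. Along the flow we write $A=A_\psi$, $S=S_\psi$, $a_{i\bar j}=g_{i\bar j}+\psi_{i\bar j}$ and $v=\p_t\psi$. Let $L=F^{i\bar j}\p_i\p_{\bar j}$ be the linearized operator and $\langle\p k,\p l\rangle_F=\operatorname{Re}F^{i\bar j}k_il_{\bar j}$. Then
\begin{equation}\label{eq:basic}
\p_tv=Lv,\qquad \p_tS=\Delta v,\qquad L\psi=m-\F,\qquad|\p k|^2\le S|\p k|_F^2 .
\end{equation}
In particular $|v|\le\|F(A_u)-h_0\|_\infty$ for all times. In each application below $F(A)$ is thus bounded in terms of $M$, and Maclaurin's inequality and Lemma~\ref{lem:alg} give
\begin{equation}\label{eq:Fbounds}
S\ge c,\qquad cS^{1/(m-1)}\le\F\le CS^{m-1}.
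\end{equation}

\section{Estimates}\label{sec:est}

Throughout this section $u\in\U_M$, and $\psi$ solves \eqref{eq:flow}. We denote the Chern connection by $\nabla$.

\subsection{A trace estimate at positive times}

\begin{prop}\label{prop:sup}
Let $0<\gamma\le1/4$ and $\e=10^{-7}\gamma^2/n^2$. Suppose that $\|h_0\|_{C^2}\le M$ and $|F(A_u)-h_0|\le\e$. Then
\[
S\le Ct^{-\gamma}\quad\text{on }X\times(0,T],
\]
where $C$ and $T>0$ depend only on $X,\omega,M,\gamma$.
\end{prop}

\begin{proof}
For $0<T\le1$ put $K=T^{1-m}+\sup_{X\times[0,T]}|\p\psi|^2$. We first show that, for $T$ small,
\begin{equation}\label{eq:claim}
\lambda_1\le CK(T/t)^\gamma\quad\text{on }X\times(0,T].
\end{equation}
Until $T$ is fixed in Step 4, no constant depends on it.

\smallskip
\emph{Step 1: the test function.} Let
\[
w(x,t)=\frac{\psi(x,2t)-\psi(x,t)}t,\qquad\eta=\frac\gamma{64},\qquad B=\frac{10^5n^2}\gamma,\qquad\zeta(s)=Bs+10B^2s^2 .
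\]
We have $|w|\le\e$ and $B\e=\gamma/100$. On $[-\e,\e]$ it follows that
\[
B/2\le\zeta'\le3B/2,\qquad\zeta''\ge8\zeta'^2,\qquad|\zeta|\le\gamma/50 .
\]
Let $\Psi(s)=\frac12C_1(s-M-3)^2$, with $C_1$ to be chosen. On the range $|\psi|\le M+2$ we have $\Psi'\le-C_1$ and $\Psi''=C_1$. The function
\[
G=\log\lambda_1+\frac\eta K|\p\psi|^2+\Psi(\psi)+\zeta(w)+\gamma\log\frac tT
\]
attains its maximum on $X\times(0,T]$ at a point $(x_0,t_0)$. To prove \eqref{eq:claim}, we assume that $\lambda_1\ge C_2K$ there, with $C_2$ large, and derive a contradiction.

Choose holomorphic coordinates such that, at this point, $g_{i\bar j}=\delta_{ij}$, $a_{i\bar j}=\lambda_i\delta_{ij}$ and $\p_1g_{i\bar j}=0$ for all $i,j$. The last condition is achieved by a quadratic change of coordinates with bounded coefficients. Replacing $\lambda_1$ by $a_{1\bar1}/g_{1\bar1}$ in $G$ gives a smooth function $\tilde G\le G$, with equality at $(x_0,t_0)$. At this point $\p\tilde G=0$ and $(L-\p_t)\tilde G\le0$.

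\smallskip
\emph{Step 2: the differential inequality.} We have $\p_1\p_{\bar1}a_{i\bar i}=\p_i\p_{\bar i}a_{1\bar1}+O(1)$ and $\p_1g_{i\bar j}=0$. Applying $\p_1\p_{\bar1}$ to \eqref{eq:flow} therefore gives
\[
(L-\p_t)a_{1\bar1}\ge\mathcal C(\p_1a)-C\lambda_1\F .
\]
Set $Z_i=\p_ia_{1\bar1}/\lambda_1$, so that $\p_1a_{i\bar1}/\lambda_1=Z_i+O(1/\lambda_1)$. Set also $\beta_1=0$ and $\beta_i=\min(\lambda_1b_i,F^{ii})$ for $i>1$. By Lemma~\ref{lem:alg}(2),
\[
\frac{\mathcal C(\p_1a)}{\lambda_1}\ge\sum_i\beta_i|Z_i+O(1/\lambda_1)|^2\ge\sum_i\Big(\beta_i-\frac{F^{ii}}{\lambda_1^2}\Big)|Z_i|^2-C\F .
\]
Hence
\begin{equation}\label{eq:loglam}
(L-\p_t)\log\frac{a_{1\bar1}}{g_{1\bar1}}\ge-\sum_ie_i|Z_i|^2-C\F,\qquad e_i=F^{ii}-\beta_i+\frac{F^{ii}}{\lambda_1^2}.
\end{equation}
If $i>1$ and $\beta_i<F^{ii}$, then $b_i<F^{ii}/\lambda_1$ and $F^{ii}-\beta_i=F^{11}-\lambda_ib_i$. So in all cases $F^{ii}-\beta_i\le F^{11}+F^{ii}|\lambda_i|/\lambda_1$. Let $Q=\sum_kF^{kk}\lambda_k^2$ and $0<\delta<1$. Once $\lambda_1^2\ge1/\delta$, we obtain
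\begin{equation}\label{eq:ei}
0\le e_i\le2F^{ii},\qquad e_i\le2\delta F^{ii}+\frac{2Q}{\delta\lambda_1^2}.
\end{equation}

Next let $P=\sum_{i,k}F^{ii}(|\nabla_i\psi_k|^2+|\psi_{k\bar i}|^2)$. Then $P\ge Q/2-\F$ and $\big|\p|\p\psi|^2\big|_F^2\le2KP$. Differentiating \eqref{eq:flow} once gives $\sum_iF^{ii}\nabla_k\psi_{i\bar i}=\p_t\psi_k+(h_0)_k$. Both $\nabla_i\nabla_{\bar i}\psi_k$ and $\nabla_{\bar i}\nabla_i\psi_k$ differ from $\nabla_k\psi_{i\bar i}$ by $O(|\psi_{i\bar i}|+|\p\psi|)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:grad}
(L-\p_t)|\p\psi|^2\ge P/2-CK\F .
\end{equation}

Write $\mathcal D=\mathcal D(A(x_0,t_0),A(x_0,2t_0))$. At the maximum point, $t\,Lw=\mathcal D+v(2t)-v(t)$ and $t\,\p_tw=2v(2t)-v(t)-w$. Together with \eqref{eq:basic}, this gives
\begin{equation}\label{eq:weights}
\begin{aligned}
(L-\p_t)\zeta(w)&\ge\zeta'\,\frac{\mathcal D-2\e}{t_0}+\zeta''|\p w|_F^2,\\
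(L-\p_t)\Psi(\psi)&\ge|\Psi'|(\F-m-1)+C_1|\p\psi|_F^2 .
\end{aligned}
\end{equation}
The identity $\p\tilde G=0$ reads $Z_i=\p_i\log g_{1\bar1}-\eta K^{-1}\p_i|\p\psi|^2-\zeta'w_i-\Psi'\psi_i$. So \eqref{eq:ei} implies
\[
\sum_ie_i|Z_i|^2\le C\F+\frac{16\eta^2}KP+8\zeta'^2|\p w|_F^2+8\delta\Psi'^2|\p\psi|_F^2+\frac{8\Psi'^2K}{\delta\lambda_1^2}Q .
\]
We combine this with \eqref{eq:loglam}, \eqref{eq:grad} and \eqref{eq:weights}, using $16\eta\le1/4$ and $\zeta''\ge8\zeta'^2$:
\begin{align*}
0\ge{}&\Big(\frac\eta{8K}-\frac{8\Psi'^2K}{\delta\lambda_1^2}\Big)Q+(C_1-8\delta\Psi'^2)|\p\psi|_F^2\\
&+(|\Psi'|-C_0)\F-(m+1)|\Psi'|+\frac{\zeta'(\mathcal D-2\e)-\gamma}{t_0}.
\end{align*}
Here $C_0$ is independent of $C_1$ and $\delta$. Take $C_1=C_0+2$, and then $\delta$ so small that $8\delta\Psi'^2\le C_1$. Finally take $C_2$ so large that the coefficient of $Q$ is nonnegative and, by \eqref{eq:Fbounds}, $\F\ge(m+1)|\Psi'|$. We arrive at
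\begin{equation}\label{eq:key}
t_0\F+\tfrac12B\mathcal D\le3B\e+\gamma\le2\gamma .
\end{equation}

\smallskip
\emph{Step 3: the contradiction.} If $t_0>T/2$, then \eqref{eq:key} and \eqref{eq:Fbounds} give $\lambda_1\le CT^{1-m}\le CK$. This is impossible for $C_2$ large.

If $t_0\le T/2$, we use that \eqref{eq:key} gives $3n\sqrt{\mathcal D}\le\gamma/50$. By Lemma~\ref{lem:alg}(3),
\[
G(x_0,2t_0)-G(x_0,t_0)\ge\gamma\log2+\log\Big(1-\frac\gamma{50}\Big)-\eta-\frac\gamma{25}-T\sup|\Psi'|\ge\frac\gamma2-T\sup|\Psi'| .
\]
For small $T$ this is positive, contrary to maximality. Thus \eqref{eq:claim} holds.

\smallskip
\emph{Step 4: the bound for $K$.} Let $\osc_\rho k=\sup_{d(x,y)\le\rho}|k(x)-k(y)|$. The rescaled interior estimates for $\Delta$ give, for small $\rho$,
\begin{equation}\label{eq:interp}
\|\p k\|_\infty\le C\big(\rho^{-1}\osc_\rho k+\rho\|\Delta k\|_\infty\big).
\end{equation}
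For $s/2\le t\le s\le T$, apply this to $k=\psi(s)-\psi(t)$ with $\rho=\sqrt{s/K}$. Since $|k|\le s$, \eqref{eq:claim} yields $\|\p k\|_\infty\le C\sqrt{Ks}\,(T/s)^\gamma$. Summing over $s=2^{-j}T$, we get
\[
\|\p\psi(t)-\p\psi(T)\|_\infty\le C\sqrt{KT}\qquad(0\le t\le T).
\]
Now let $\rho=\sqrt{T/K}$. If $\osc_\rho u\le T$, then $\osc_\rho\psi(T)\le3T$, and \eqref{eq:interp} gives $\|\p\psi(T)\|_\infty\le C\sqrt{KT}$. In that case $K\le T^{1-m}+C_3KT$. We fix $T$ small enough for the preceding steps and with $C_3T\le1/2$, so that $K\le2T^{1-m}$. If instead $\osc_\rho u>T$, the equicontinuity of $\U_M$ bounds $\rho$ from below. In both cases $K\le C$.
\end{proof}

\subsection{Integral estimates in both time directions}
Put $N=4n+2$ and $p_0=nN$.

\begin{prop}\label{prop:int}
Let $p\ge p_0$ and $\Lambda=1+\|h_0\|_{C^2}$, and suppose that $|F(A_u)-h_0|\le1/(60p)$. There are constants $c_*,C>0$, depending only on $X,\omega,M$, such that $T_p:=c_*(p\Lambda\|S_u\|_p)^{-N}\le1$ and
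\begin{gather}
C^{-1}\int S_u^p\,dV\le\int S(t)^p\,dV\le C\int S_u^p\,dV\qquad(0\le t\le T_p),\label{eq:twosided}\\
\int_0^{T_p}\big\|\p S^{(p-1)/2}\big\|_2^2\,dt\le C\int S_u^p\,dV.\label{eq:energy}
\end{gather}
\end{prop}

\begin{proof}
All constants below are independent of $p$ and $\Lambda$. Let $d\nu=e^{h_0}dV$. This measure is comparable to $dV$, because $|h_0|\le M+1$. Up to the normalizing factor of $dV$, we have $e^vd\nu=\omega_\psi^m\wedge\omega^{n-m}$ and $Lk\,e^vd\nu=m\,dd^ck\wedge\omega_\psi^{m-1}\wedge\omega^{n-m}$. Since $d\omega_\psi=d\omega$, the differential of $\omega_\psi^{m-1}\wedge\omega^{n-m}$ is $O(S^{m-1})$. Stokes' theorem gives, for real functions $l$ and $k$,
\begin{align}
\int l\,Lk\,e^vd\nu&=-\int\langle\p l,\p k\rangle_F\,e^vd\nu+O\Big(\int|l|\,S^{m-1}|\p k|\,dV\Big),\label{eq:ibpL}\\
\int l\,\Delta k\,d\nu&=-\int\langle\p l,\p k\rangle\,d\nu+O\Big(\Lambda\int|l|\,|\p k|\,dV\Big).\label{eq:ibpD}
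\end{align}
At each time put
\[
I=\int S^{p-2}|\p S|_F^2\,d\nu,\qquad E=\int S^p|\p v|_F^2\,d\nu,\qquad R=\Lambda^2\int S^{p+2m}\,dV .
\]
The last inequality in \eqref{eq:basic} and Cauchy--Schwarz show that
\begin{gather*}
\int S^{p-2}|\p S||\p v|\,d\nu\le\sqrt{IE},\qquad\int S^{p-1}|\p v|^2d\nu\le E,\\
\int S^{p+m-2}|\p S|\,dV\le C\sqrt{IR},\qquad\Lambda\int S^{p+m-1}|\p v|\,dV\le C\sqrt{ER}.
\end{gather*}
We use these bounds, and $1/2\le e^v\le2$, without further comment.

\smallskip
\emph{Step 1: an estimate at a fixed time.} In a unitary frame diagonalizing $A$,
\[
\Delta F(A)=\sum_{i,k}F^{ii}\nabla_k\nabla_{\bar k}a_{i\bar i}-\sum_k\mathcal C(\nabla_kA).
\]
The commutation formulas give $\nabla_k\nabla_{\bar k}a_{i\bar i}=\nabla_i\nabla_{\bar i}a_{k\bar k}+O(|\nabla A|+S)$, where $|\nabla A|^2=\sum_k|\nabla_kA|^2$. By Lemma~\ref{lem:alg}(2) and \eqref{eq:Fbounds},
\[
LS\ge\Delta v+\Delta h_0+\frac{|\nabla A|^2}{S^2}-C\F(|\nabla A|+S)\ge\Delta v-C\Lambda S^{2m}.
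\]
Multiply by $S^{p-1}e^v$ and integrate against $d\nu$. Then \eqref{eq:ibpL} and \eqref{eq:ibpD} give
\[
\frac{p-1}2I\le2(p-1)\sqrt{IE}+2E+C\big(\sqrt{IR}+\sqrt{ER}+R\big).
\]
Dividing by $p-1\ge1$ and using Young's inequality, we get
\begin{equation}\label{eq:IE}
I\le64E+CR .
\end{equation}

\smallskip
\emph{Step 2: two almost monotone quantities.} Let $\theta_\pm(v)=1\pm60p^2v^2$. Since $|v|\le1/(60p)$,
\[
|\theta_\pm-1|\le1/60,\qquad|\theta_\pm'|\le2p,\qquad\theta_\pm''=\pm120p^2 .
\]
By \eqref{eq:basic}, the integrals $J_\pm=\int S^p\theta_\pm(v)\,d\nu$ satisfy
\[
J_\pm'=p\int S^{p-1}\theta_\pm\,\Delta v\,d\nu+\int S^p\theta_\pm'\,Lv\,d\nu .
\]
By \eqref{eq:ibpD}, the first term has absolute value at most $2p^2\sqrt{IE}+2p^2E+Cp\sqrt{ER}$. By \eqref{eq:ibpL} with $l=S^p\theta_\pm'e^{-v}$, the second term equals
\[
-\int\Big((\theta_\pm''-\theta_\pm')S^p|\p v|_F^2+pS^{p-1}\theta_\pm'\langle\p S,\p v\rangle_F\Big)d\nu+O\big(p\sqrt{ER}\big).
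\]
This differs from $\mp120p^2E$ by at most $2pE+2p^2\sqrt{IE}+Cp\sqrt{ER}$. By \eqref{eq:IE}, we have $\sqrt{IE}\le8E+C\sqrt{ER}$. Therefore
\begin{equation}\label{eq:J1}
\pm J_\pm'\le p^2\big(-84E+C\sqrt{ER}\big)\le p^2(-I+CR).
\end{equation}

\smallskip
\emph{Step 3: the remainder.} Let $k=S^{(p-1)/2}$. Then $\|\p k\|_2^2\le Cp^2I$ and $\|k\|_2^2\le C\int S^pdV$. Since $p\ge2n(2m+1)$, the inequalities of H\"older and Sobolev give
\begin{align*}
\int S^{p+2m}dV&\le\|S^{2m+1}\|_{2n}\|k\|_{4n/(2n-1)}^2\le\|S\|_p^{2m+1}\|k\|_2\|k\|_{2n/(n-1)}\\
&\le C\|S\|_p^{2m+1}\|k\|_2\big(p\sqrt I+\|k\|_2\big).
\end{align*}
Inserting this in \eqref{eq:J1} and using Young's inequality, we obtain
\begin{equation}\label{eq:J2}
\pm J_\pm'+\tfrac12p^2I\le C\big(p\Lambda\|S(t)\|_p\big)^NJ_\pm .
\end{equation}

Choose $C_4\ge1$ with $C_4^{-1}\int S^pdV\le J_\pm\le C_4\int S^pdV$. If $c_*$ is small, then $T_p\le1$, and the coefficient of $J_\pm$ in \eqref{eq:J2} is at most $T_p^{-1}\log2$ as long as $\|S(t)\|_p\le4C_4^2\|S_u\|_p$. While this holds and $t\le T_p$, we have $J_+(t)\le2J_+(0)$, hence $\|S(t)\|_p\le2C_4^2\|S_u\|_p$. By continuity, the bound persists on $[0,T_p]$. On this interval \eqref{eq:J2} gives $J_+(t)\le2J_+(0)$, $J_-(0)\le2J_-(t)$ and $\int_0^{T_p}p^2I\,dt\le CJ_+(0)$. These imply \eqref{eq:twosided} and \eqref{eq:energy}.
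\end{proof}

\subsection{Estimates for the Laplacian}

\begin{theorem}\label{thm:Lp}
There is $c_n>0$, depending only on $n$, with the following property. Let $1<p<\infty$, $u\in\U_M$, $h_0\in C^\infty(X)$, $\|h_0\|_{C^2}\le M$ and $|F(A_u)-h_0|\le c_n/p$. Then $\|S_u\|_p\le C(X,\omega,M,p)$.
\end{theorem}

\begin{proof}
Let $\gamma=1/(2N)$, take $\e$ and $T$ from Proposition~\ref{prop:sup}, and put $c_n=\min(\e,1/(60p_0))$. With $q=\max(p,p_0)$, we have $c_n/p\le\min(\e,1/(60q))$. So both propositions apply, the second with exponent $q$. At the time $t=\min(T,T_q)$ they give
\[
\|S_u\|_q\le C\|S(t)\|_q\le Ct^{-\gamma}\le C\big(1+\|S_u\|_q^{1/2}\big).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:Dini}
Let $u\in\U_M$, and suppose that $h=F(A_u)$ has a Dini modulus $\mu$. Then $S_u\le C(X,\omega,M,\mu)$.
\end{theorem}

\begin{proof}
Let $\kappa=1+1/(2n)$, $p_j=\kappa^jp_0$ and $y_j=\|S_u\|_{p_j}$. Theorem~\ref{thm:Lp}, with $h_0=\Pi_rh$ for a fixed small $r$, bounds $y_0$.

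Fix $j$ and write $p=p_j$. Let $r_j'$ be the largest $r\le r_0$ with $\mu(r)\le1/(60\kappa p)$. Run the flow with $h_0=\Pi_{r_j'}h$, so that $\Lambda\le C(r_j')^{-2}$. Proposition~\ref{prop:int} applies to this flow with both exponents $p$ and $\kappa p$, and $T_{\kappa p}\le T_p$.

Let $k=S^{(p-1)/2}$. By \eqref{eq:twosided} and \eqref{eq:energy} for the exponent $p$, there is a time $\tau\le T_{\kappa p}$ with
\[
\|k(\tau)\|_2^2+\|\p k(\tau)\|_2^2\le CT_{\kappa p}^{-1}y_j^p .
\]
Since $\kappa p\le(p-1)n/(n-1)$, the Sobolev inequality gives $\|S(\tau)\|_{\kappa p}^{p-1}\le CT_{\kappa p}^{-1}y_j^p$. The first inequality in \eqref{eq:twosided}, for the exponent $\kappa p$, takes us back to time $0$:
\[
y_{j+1}^{p-1}\le C\|S(\tau)\|_{\kappa p}^{p-1}\le C\big(p\,(r_j')^{-2}y_{j+1}\big)^Ny_j^p .
\]
As $p_j\ge2N$, it follows that
\[
\log^+y_{j+1}\le\Big(1+\frac C{p_j}\Big)\log^+y_j+\frac C{p_j}\log\frac{p_j}{r_j'} .
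\]
The series $\sum p_j^{-1}\log p_j$ converges. If $r_j'<r\le r_0$, then $p_j^{-1}<60\kappa\mu(r)$. Summing a geometric series, we find
\[
\sum_j\frac1{p_j}\log\frac{r_0}{r_j'}=\int_0^{r_0}\Big(\sum_{j:\,r_j'<r}\frac1{p_j}\Big)\frac{dr}r\le C\int_0^{r_0}\frac{\mu(r)}r\,dr .
\]
Hence $(y_j)$ is bounded, and $\sup S_u=\lim y_j\le C$.
\end{proof}

For the K\"ahler Monge--Amp\`ere equation, the backward estimate survives without any smallness assumption, provided that $p$ is close to $1$.

\begin{theorem}\label{thm:MA}
Let $m=n$ and let $\omega$ be K\"ahler. There are $p>1$ and $C$, depending only on $X,\omega,M$, such that $\|S_u\|_p\le C$ for all $u\in\U_M$.
\end{theorem}

\begin{proof}
Take $h_0=0$ and $0\le t\le1$, so that $|v|\le M$ and $|\psi|\le2M$. Let $1<p\le2$; the constants below do not depend on $p$. The Aubin--Yau inequality $L\log S\ge S^{-1}\Delta F(A)-C_0\F$ \cite{Yau} gives $(\p_t-L)\log S\le C_0\F$. Put
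\[
Y=p\log S+p\,(\psi-2M-C_0-1)^2+v^2 .
\]
By \eqref{eq:basic}, $(\p_t-L)Y\le C-\F-2|\p\psi|_F^2-2|\p v|_F^2$. Since $\omega$ is closed, \eqref{eq:ibpL} holds with no error term. Thus
\begin{align*}
\frac d{dt}\int e^{Y+v}dV&=\int\Big((\p_t-L)Y-|\p Y|_F^2-\langle\p Y,\p v\rangle_F\Big)e^{Y+v}dV\\
&\le\int\Big(C-\F-|\p\psi|_F^2-|\p v|_F^2-\tfrac12|\p Y|_F^2\Big)e^{Y+v}dV .
\end{align*}
The function $e^{Y+v}$ is comparable to $S^p$, and $|\p\log S|_F\le C(|\p Y|_F+|\p\psi|_F+|\p v|_F)$. With $y=\int S_u^pdV$, Gronwall's lemma gives
\begin{equation}\label{eq:carleson}
\int_0^1\!\!\int S^p\big(\F+|\p v|_F^2+|\p\log S|_F^2\big)dV\,dt\le Cy .
\end{equation}
On the other hand,
\[
\frac d{dt}\int S^pdV=-p(p-1)\int S^{p-2}\langle\p S,\p v\rangle\,dV\ge-2(p-1)\int S^p|\p\log S|_F|\p v|_F\,dV .
\]
By \eqref{eq:carleson}, $\int S(t)^pdV\ge y-C(p-1)y$ for all $t\le1$. Fix $p>1$ so that the right side is at least $y/2$. Since $\F\ge cS^{1/(n-1)}$, H\"older's inequality and \eqref{eq:carleson} give $(y/2)^{1+1/(p(n-1))}\le Cy$. Hence $y\le C$.
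\end{proof}

\section{Regularity of solutions}\label{sec:reg}

\subsection{Proof of the regularity theorems}
The passage from a Laplacian bound to $C^2$ regularity is Caffarelli's perturbation argument \cite[Chapter 8]{CC}, in its Dini form (compare \cite{Kov}). We include it because our operator depends on the point.

\begin{lemma}\label{lem:C2}
Let $\mu$ be a Dini modulus. The functions $u\in\U_M$ for which $S_u\le M$ and $F(A_u)$ has modulus $\mu$ form a relatively compact subset of $C^2(X)$.
\end{lemma}

\begin{proof}
We may assume that $\mu(r)\ge r$. The matrices $A_u$ lie in the compact subset $\mathcal K=\{A\in\Gamma_m:\operatorname{tr}A\le M,\ |F(A)|\le M\}$ of $\Gamma_m$. The function
\[
\hat F(A)=\min_{A_0\in\mathcal K}\big(F(A_0)+DF(A_0)[A-A_0]\big)
\]
is concave and uniformly elliptic, and it equals $F$ on $\mathcal K$. Fix a point of a chart, and make an affine change of coordinates so that it is the origin and $g_{i\bar j}(0)=\delta_{ij}$. Then $\mathcal G(D^2k)=\hat F(\delta_{ij}+k_{i\bar j})-F(A_u(0))$ is a concave uniformly elliptic operator in the real Hessian. As $(u_{i\bar j})$ is bounded, $|\mathcal G(D^2u)|\le C\mu(|z|)$.

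Let $\rho_l=\rho^l\rho_0$, with $\rho,\rho_0$ small. We construct quadratic polynomials $P_l$ with $\mathcal G(D^2P_l)=0$, starting from $P_0=\sum u_{i\bar j}(0)z^i\bar z^j$. Put $d_l=\rho_l^{-2}\sup_{B_{\rho_l}}|u-P_l|$. Solve $\mathcal G(D^2k)=0$ in $B_{\rho_l}$ with $k=u$ on the boundary. The comparison principle gives $|u-k|\le C\rho_l^2\mu(\rho_l)$. Let $P_{l+1}$ be the second order Taylor polynomial of $k$ at $0$. The Evans--Krylov estimate \cite[Theorem 6.6]{CC}, applied to $k-P_l$, gives for some $\beta>0$
\[
\sup_{B_{\rho_l}}|P_{l+1}-P_l|\le C\rho_l^2(d_l+\mu(\rho_l)),\qquad d_{l+1}\le C\rho^\beta d_l+C\rho^{-2}\mu(\rho_l).
\]
Fix $\rho$ with $C\rho^\beta\le1/2$. By the Dini condition, $d_l+\mu(\rho_l)$ is dominated by a summable sequence independent of $u$ and of the point. So $P_l$ converges to a polynomial $P$ with uniformly bounded coefficients, and $u-P=o(|z|^2)$ uniformly. Thus $P$ is the Taylor polynomial of $u$. Comparing these polynomials at nearby points shows that the Hessians $D^2u$ are uniformly bounded and equicontinuous.
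\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $u_j$ be given by Lemma~\ref{lem:approx}. In case (a), choose a smooth $h_0$ with $\|h-h_0\|_\infty<c_n/p$. By \eqref{eq:approx}, $|F(A_{u_j})-h_0|\le c_n/p$ for large $j$. Theorem~\ref{thm:Lp} bounds $\Delta u_j$ in $L^p$. By the Calder\'on--Zygmund inequality, $(u_j)$ is bounded in $W^{2,p}$, and so $\varphi\in W^{2,p}$.

In case (b), normalize $\sup\varphi=0$. Ko{\l}odziej's estimate \cite{Kol} bounds $\|\varphi\|_\infty$, and hence $M$, in terms of $\|h\|_\infty$. We conclude in the same way from Theorem~\ref{thm:MA}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $h=f(\cdot,\varphi)$, or $h=f(\cdot,\varphi,d\varphi)$ in the gradient dependent case. Then $h$ is bounded, so $\varphi$ is continuous by Lemma~\ref{lem:approx}. Hence $h$ is continuous, and (1) follows from Theorem~\ref{thm:bounded}(a). The proof of that theorem also shows that the $u_j$ are bounded in $C^1$.

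For (2), note that $\varphi\in C^{1,1/2}$ by (1). If $\mu$ is a Dini modulus of $f$ on the relevant compact set, then $h$ has the modulus $\mu(C\sqrt r)$, which is again Dini. By \eqref{eq:approx}, the functions $F(A_{u_j})$ have a common Dini modulus. Theorem~\ref{thm:Dini} and Lemma~\ref{lem:C2} show that $u_j\to\varphi$ in $C^2$.

For (3), part (2) gives $\varphi\in C^2$, so that $h\in C^\alpha$. Now $F(A_{u_j})$ is bounded in $C^\alpha$, and $u_j$ and $\Delta u_j$ are bounded. By \cite{TWWY,Chu}, such bounds imply a uniform $C^{2,\alpha}$ bound. So $\varphi\in C^{2,\alpha}$, and $A_\varphi$ takes values in a compact subset of $\Gamma_m$. If $f$ is smooth, difference quotients and the linear Schauder estimates show that $\varphi$ is smooth.
\end{proof}

\subsection{Optimality}
As in Wang's real examples \cite{Wan}, the solutions below have sublevel sets which become more and more eccentric near a point.

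\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $X=\mathbb C^n/4(\mathbb Z+\sqrt{-1}\,\mathbb Z)^n$ and $\omega=dd^c|z|^2$. For $s\ge0$ let $a(s)=\rho(s)(e^s,1,\dots,1)$, where $\rho(s)>0$ is determined by $\sigma_m(a(s))=\binom nm$. Then $a(0)=(1,\dots,1)$ and $-1/m\le(\log\rho)'\le0$. So $|(\log a_i)'|\le1$ and $a_1(s)\ge e^{s/2}$.

Let $0\le\e_j\le\e_*$ for $j\ge0$, where $\e_*$ is a small dimensional constant. Put
\[
s_j=\e_0+\dots+\e_{j-1},\qquad q_j=\sum_ia_i(s_j)|z_i|^2,\qquad E_j=\{4^jq_j<1\}.
\]
Fix a smooth function $\chi$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. Define
\[
\varphi=\sum_{j\ge0}\chi(4^jq_j)(q_{j+1}-q_j),
\]
extended by zero outside the unit ball. Since $e^{-\e_j}q_j\le q_{j+1}\le e^{\e_j}q_j$, the series converges uniformly and $E_{j+1}\subset\{4^jq_j<1/3\}$. On $E_j\setminus E_{j+1}$,
\[
U:=|z|^2+\varphi=q_j+\chi(4^jq_j)(q_{j+1}-q_j).
\]
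In the coordinates $w_i=2^j\sqrt{a_i(s_j)}\,z_i$ we have $4^jU=|w|^2+O(\e_j)$ in $C^3$. Hence
\[
(1-C\e_j)\,dd^cq_j\le\omega_\varphi\le(1+C\e_j)\,dd^cq_j .
\]
It follows that $h=F(A_\varphi)=\sum_jh_j$, where the $h_j$ are smooth, have disjoint supports contained in $\{1/2\le4^jq_j\le3/4\}$, and satisfy $|h_j|\le C\e_j$. On the support of $h_j$ we have $|D^3U|\le C\e_j2^je^{3s_j/2}$ and $\F\le Ce^{(m-1)s_j}$. So $|dh_j|\le C\e_j4^j$ if $\e_*$ is small. The partial sums of the series are smooth and admissible, with densities converging boundedly almost everywhere. By (W3), $\varphi$ solves \eqref{eq:h}.

On the shell $\{1/3<4^jq_j<1/2\}$ we have $U=q_{j+1}$, so $n+\Delta\varphi\ge e^{s_j/2}$. This shell has volume at least $c\,4^{-nj}e^{-ns_j}\ge c\,e^{-2nj}$.

For (a), take $\e_j=4n/p$. Then $\|h\|_\infty\le C_n/p$, while each shell contributes at least $c$ to $\int(n+\Delta\varphi)^p$.

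For (b), take $\e_j=c\,\mu(4^{-j})$ with $c$ small. As $\mu$ is not Dini, $s_j\to\infty$, and $\Delta\varphi$ is unbounded. Since $\mu$ is concave and nondecreasing,
\[
|h_j(x)-h_j(y)|\le Cc\,\mu(4^{-j})\min\big(1,4^jd(x,y)\big)\le Cc\,\mu(d(x,y)).
\]
At most two of the $h_j$ contribute to $h(x)-h(y)$. So $h$ has modulus $\mu$ when $c$ is small.
\end{proof}

\begin{thebibliography}{TWWY}
\bibitem[BLZ]{BLZ} P. Badiane, C. H. Lu, A. Zeriahi, \emph{Complex Monge--Amp\`ere equations on Hermitian manifolds: from bounded to smooth solutions}, arXiv:2610.06473.
\bibitem[Caf]{Caf} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990).
\bibitem[CC]{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, AMS Colloq. Publ. 43, 1995.
\bibitem[CH]{CH} X. Chen, W. He, \emph{The complex Monge--Amp\`ere equation on compact K\"ahler manifolds}, Math. Ann. 354 (2012).
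\bibitem[CX]{CX} J. Cheng, Y. Xu, \emph{Interior $W^{2,p}$ estimate for small perturbations to the complex Monge--Amp\`ere equation}, Calc. Var. PDE 62 (2023).
\bibitem[Chu]{Chu} J. Chu, \emph{$C^{2,\alpha}$ regularities and estimates for nonlinear elliptic and parabolic equations in geometry}, Calc. Var. PDE 55 (2016).
\bibitem[DFS]{DFS} G. De Philippis, A. Figalli, O. Savin, \emph{A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation}, Math. Ann. 357 (2013).
\bibitem[DK]{DK} S. Dinew, S. Ko{\l}odziej, \emph{Liouville and Calabi--Yau type theorems for complex Hessian equations}, Amer. J. Math. 139 (2017).
\bibitem[DZ]{DZ} W. Dong, R. Zhang, \emph{Second order estimates for equations with sums of Hessian operators on Hermitian manifolds}, arXiv:2603.19045.
\bibitem[Fa25]{Fa25} Y. Fang, \emph{Continuity of solutions to complex Hessian equations on compact Hermitian manifolds}, arXiv:2510.14690.
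\bibitem[Fa26]{Fa26} Y. Fang, \emph{Smoothness of bounded solutions to complex Hessian equations on compact Hermitian manifolds}, arXiv:2610.06719.
\bibitem[G{\aa}r]{Gar} L. G{\aa}rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959).
\bibitem[HMW]{HMW} Z. Hou, X.-N. Ma, D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. 17 (2010).
\bibitem[JLZ]{JLZ} X. Jin, J. Liu, X. Zhang, \emph{Global $C^{2,\alpha}$ estimates for complex $k$-Hessian equations on compact Hermitian manifolds}, arXiv:2612.15060.
\bibitem[JLZ2]{JLZ2} X. Jin, J. Liu, X. Zhang, \emph{Interior regularity of real and complex $k$-Hessian equations}, arXiv:2612.06142.
\bibitem[Ko{\l}]{Kol} S. Ko{\l}odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem[KN16]{KN16} S. Ko{\l}odziej, N. C. Nguyen, \emph{Weak solutions of complex Hessian equations on compact Hermitian manifolds}, Compos. Math. 152 (2016).
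\bibitem[KN23]{KN23} S. Ko{\l}odziej, N. C. Nguyen, \emph{Complex Hessian measures with respect to a background Hermitian form}, arXiv preprint, 2023.
\bibitem[Kov]{Kov} J. Kovats, \emph{Fully nonlinear elliptic equations and the Dini condition}, Comm. PDE 22 (1997).
\bibitem[LWZ]{LWZ} H. Li, B. Wang, K. Zheng, \emph{Global $C^{2,\alpha}$ estimate for complex Monge--Amp\`ere equations on compact K\"ahler manifolds}, arXiv:2610.14870.
\bibitem[Lyu]{Lyu} Y. Lyu, \emph{Interior $W^{2,p}$ regularity for the $k$-Hessian equation}, arXiv:2611.25242.
\bibitem[NV]{NV} F. Nazarov, A. Volberg, \emph{Heat extension of the Beurling operator and estimates for its norm}, St. Petersburg Math. J. 15 (2004).
\bibitem[PPZ]{PPZ} D. H. Phong, S. Picard, X. Zhang, \emph{A second order estimate for general complex Hessian equations}, Anal. PDE 9 (2016).
\bibitem[PT]{PT} D. H. Phong, T. D. T\^o, \emph{Fully non-linear parabolic equations on compact Hermitian manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
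\bibitem[Sch]{Sch} T. Schmidt, \emph{$W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation}, Adv. Math. 240 (2013).
\bibitem[Sz\'e]{Sze} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).
\bibitem[ST]{ST} G. Sz\'ekelyhidi, V. Tosatti, \emph{Regularity of weak solutions of a complex Monge--Amp\`ere equation}, Anal. PDE 4 (2011).
\bibitem[TWWY]{TWWY} V. Tosatti, Y. Wang, B. Weinkove, X. Yang, \emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. PDE 54 (2015).
\bibitem[TW]{TW} V. Tosatti, B. Weinkove, \emph{The complex Monge--Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Wan]{Wan} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. 123 (1995).
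\bibitem[Yau]{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
\bibitem[Zha]{Zha} D. Zhang, \emph{Hessian equations on closed Hermitian manifolds}, Pacific J. Math. 291 (2017).
\end{thebibliography}

\end{document}
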